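\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\HH}{\mathbb H}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\rank}{\mathrm{rank}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\Zb}{\overline{\mathcal Z}}
\newcommand{\Cb}{\overline{\mathcal C}}
\newcommand{\Kb}{\overline{\mathcal K}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{bigtheorem}{Theorem}
\newtheorem{bigcorollary}[bigtheorem]{Corollary}
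\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}

\begin{document}
\title[Modularity on proper integral models]{Kudla's modularity conjecture on proper integral models of orthogonal Shimura varieties of arbitrary discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every even lattice of signature $(n,2)$ we construct special cycle classes of all codimensions on a toroidal compactification, over $\Z$, of the associated Shimura variety. We prove that their generating series becomes a Siegel modular form once an explicit non-holomorphic series of boundary classes is added. No prime is inverted and the model is not assumed to be regular. Removing the boundary and inverting finitely many primes recovers a theorem of Howard and Madapusi.
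\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $L$ be an even lattice in a rational quadratic space $(V,Q)$ of signature $(n,2)$, where $n\ge1$. Write $[x,y]=Q(x+y)-Q(x)-Q(y)$, and let $L^\vee$ be the dual lattice. The group $G=\mathrm{GSpin}(V)$ and the level subgroup $\mathsf K=G(\A_f)\cap C(L_{\widehat\Z})^\times$ cut out by the Clifford algebra define a Shimura variety $M$, which is a smooth Deligne--Mumford stack of dimension $n$ over $\Q$. We put no condition on $L$, so the level may be arbitrarily deep.

For $T\in\Sym_d(\Q)$ and $\mu\in(L^\vee/L)^d$ there is a special cycle $Z(T,\mu)\to M$ of codimension $\rank(T)$. Kudla \cite{Kud} conjectured that these cycles are the coefficients of a Siegel modular form, and asked for versions of this statement on integral models and on toroidal compactifications. Our aim is to prove one on a model of $M$ that is proper over $\Spec(\Z)$.

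\subsection{Modularity on the regular integral model}

Let $\omega$ be the line bundle of modular forms of weight one. Let $S_{L,d}$ be the space of functions on $(L^\vee/L)^d$, with its basis of characteristic functions $\phi_\mu$ and the dual basis $\phi_\mu^*$. The metaplectic cover $\widetilde\Gamma_d$ of $\Sp_{2d}(\Z)$ acts on it by the Weil representation $\omega_{L,d}$, which we normalize as in \cite[\S4.1]{HM}. For $\tau$ in the Siegel half-space $\mathcal H_d$ put $v=\mathrm{Im}(\tau)$ and $q^T=e^{2\pi i\mathrm{Tr}(T\tau)}$. All Chow groups have rational coefficients.

The modularity of the classes $c_1(\omega^{-1})^{d-\rank(T)}\cdot Z(T,\mu)\in\CH^d(M)$ is due to Borcherds \cite{Bor} for $d=1$. In general it is due to Bruinier and Raum \cite{BR}, who built on the thesis of Zhang \cite{Zha}. It was lifted to an integral model in \cite{HM}.

\begin{bigtheorem}[Howard--Madapusi]\label{thm:HM}
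Let $\Sigma$ be a finite set of primes that contains every odd $p$ with $p^2\mid[L^\vee:L]$, and contains $2$ unless $L_2$ is hyperspecial. The regular model of $M$ over $\Z[\Sigma^{-1}]$ carries codimension $d$ classes $\mathcal C(T,\mu)$, extending those above, for which
\[
\sum_{T,\mu}\mathcal C(T,\mu)\otimes\phi^*_\mu\cdot q^T
\]
is a holomorphic Siegel modular form of weight $1+\frac n2$ and representation $\omega_{L,d}^*$.
\end{bigtheorem}

This theorem leaves out the fibers above $\Sigma$, and it leaves out the boundary.

Most earlier work on the boundary concerns divisors. Over $\C$, Bruinier and Zemel \cite{BZ} found boundary multiplicities that make the series of special divisors modular, and Tayou \cite{Tay} works with an integral version for maximal lattices. Engel, Greer and Tayou \cite{EGT} showed that the Zariski closures of the special divisors form a mixed mock modular form, and computed its completion; see also Garc\'ia \cite{Gar}. Bruinier, Rosu and Zemel \cite{BRZ} treat the degree zero part of the series of special $0$-cycles. Greer and Tayou \cite{GT1} prove a result in the cohomology of unitary Shimura varieties, and survey the problem in \cite{GT2}.

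\subsection{Modularity on a proper model over \texorpdfstring{$\Z$}{Z}}

Embed $L$ primitively in a self-dual even lattice $L^\sharp$ with positive definite orthogonal complement $\Lambda$. The Shimura variety of $L^\sharp$ has a smooth model over $\Z$, with smooth toroidal compactifications \cite{Mad}. Normalizing these in $M$ produces normal flat $\Z$-stacks
\[
\cM\subset\Mb,
\]
with $\Mb$ proper. We show in \S\ref{ss:general} that, up to refinement of the cone decomposition, they do not depend on $\Lambda$. We write $\CH^d(\Mb)$ for codimension $d$ cycles modulo rational equivalence. The following is proved in \S\ref{ss:classes}.

\begin{bigtheorem}\label{thm:classes}
There are canonical classes $\Cb(T,\mu)\in\CH^d(\Mb)$, zero unless $T$ is positive semi-definite, whose restrictions to $\cM_{\Z[\Sigma^{-1}]}$ are the classes of Theorem \ref{thm:HM}. In the generic fiber, $\Cb(T,\mu)$ is $c_1(\omega^{-1})^{d-\rank(T)}$ times the Zariski closure of $Z(T,\mu)$.
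\end{bigtheorem}

The generating series of these classes is not modular in general. In \S\ref{ss:correction} we define, for every symmetric $T$, a class supported on the boundary,
\begin{equation}\label{eq:R}
\mathcal R(T,\mu,v)=\sum_\sigma a_\sigma(T,\mu,v)\,[\mathcal X_\sigma]+\sum_J[\gamma_J(T,\mu,v)]\in\CH^d(\Mb)_\R .
\end{equation}
The $\mathcal X_\sigma$ are the closures of the codimension $d$ strata above the zero-dimensional cusps, and $a_\sigma$ is an integral of a theta series over the hyperbolic simplex cut out by the cone $\sigma$. The second sum runs over the one-dimensional cusps. Its terms are classes on Kuga--Sato varieties, given by polynomials in $v^{-1}$.

When $d=1$ the coefficient of the divisor of a ray with primitive generator $\rho$ is
\[
\frac{|\rho|}{4\pi\sqrt{2v}}\sum_{Q(x)=T}\int_1^\infty e^{-2\pi rv[x,\rho]^2/|\rho|^2}\,\frac{dr}{r^{3/2}},\qquad|\rho|^2=-[\rho,\rho],
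\]
where $x$ runs over a coset of the Lorentzian lattice of the cusp, and $\gamma_J$ is $1/(4\pi v)$ times a representation number. One recognizes the non-holomorphic parts of Zagier's Eisenstein series of weight $3/2$ and of $E_2$, as in \cite{EGT}.

Define
\[
\widehat\phi_L(\tau)=\sum_{T,\mu}\big(\Cb(T,\mu)+\mathcal R(T,\mu,v)\big)\otimes\phi_\mu^*\cdot q^T .
\]
Our main result is proved in \S\ref{ss:main}.

\begin{bigtheorem}\label{thm:main}
Let $L$ be any even lattice of signature $(n,2)$, and let $d\ge1$. The coefficients of $\widehat\phi_L$ lie in a finite-dimensional subspace of $\CH^d(\Mb)\otimes S^*_{L,d}$. The series converges absolutely to a smooth function on $\mathcal H_d$, and this function transforms under $\widetilde\Gamma_d$ as a Siegel modular form of weight $1+\frac n2$ and representation $\omega^*_{L,d}$.
\end{bigtheorem}

Restriction to $\cM$ kills \eqref{eq:R}. This removes the hypothesis on $\Sigma$ from Theorem \ref{thm:HM}.

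\begin{bigcorollary}\label{cor:open}
For every $L$ and $d$, the restrictions of the classes $\Cb(T,\mu)$ to the model $\cM$ over $\Z$ are the coefficients of a holomorphic Siegel modular form of weight $1+\frac n2$ and representation $\omega^*_{L,d}$.
\end{bigcorollary}

We do not consider Green currents or arithmetic Chow groups.

\subsection{Outline of the paper}

The models and their cycles are constructed in \S\ref{s:models}.

Theorem \ref{thm:main} is first proved for self-dual $L$ with $n\ge3d+4$. For such a lattice we isolate in \S\ref{s:boundary} a finite-dimensional space of boundary classes, and show that its elements are detected by their degrees on finitely many complex test cycles. The use of intersection numbers on the boundary follows \cite{EGT} and \cite{GT1}. The correction \eqref{eq:R} is defined in \S\ref{s:theta}. In \S\ref{s:low} we deduce from \cite{HM} that $\widehat\phi_L$ is modular modulo this space of boundary classes. We then identify its degree on each test cycle with a theta integral over a chain in hyperbolic space.

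In \S\ref{s:all} we pass to an arbitrary $L$. Pulling back from $L^\sharp$ shows that the contraction of $\widehat\phi_L$ with the vector-valued theta series of $\Lambda$ is modular. In the embedding trick of \cite{HM} the lattice $\Lambda$ is self-dual, and one divides by its theta series. Here we prove that the contractions, for varying $\Lambda$, detect modularity. As a result we never need to know the irreducible components of the bad fibers of $\Mb$.

\section{The compactification and its special cycles}\label{s:models}

We use proper pushforward, Chern classes, and refined Gysin maps for local regular immersions, as in \cite[Chapters 6 and 20]{Ful} and \cite{Vis}. A morphism from a flat $\Z$-stack to a smooth $\Z$-stack induces a pullback on Chow groups, because its graph is a local regular immersion. Following \cite{HM}, a \emph{generalized Cartier divisor} is a finite unramified morphism that is, \'etale locally on the target, a disjoint union of effective Cartier divisors. For a tuple $x$ we write $Q(x)=\frac12([x_i,x_j])$. The hyperbolic plane over $\Z$ is denoted $H$.

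\subsection{The boundary of the complex fiber}\label{ss:complex}

Each connected component of $M(\C)$ is a quotient $\Gamma\backslash\mathcal D^+$, and comes with a lattice in the genus of $L$. We treat one component at a time, and keep calling the lattice $L$. References for what follows are \cite{AMRT} and \cite{BZ}.

A zero-dimensional cusp is given by an isotropic line $I\subset V$. Put
\[
W=I^\perp/I,\qquad N=(L\cap I^\perp)/(L\cap I).
\]
Then $\mathcal D^+$ is a tube domain $W_\R+iC$, where $C$ is one of the two cones of negative vectors in $W_\R$. The translations in $\Gamma$ form the lattice $N$, and $x\in N^\vee$ defines a character $\chi^x(z)=e^{2\pi i[x,z]}$ of the torus $W_\C/N$.

A one-dimensional cusp is given by an isotropic plane $J$. Put
\[
D=J^\perp/J,\qquad N_J=(L\cap J^\perp)/(L\cap J).
\]
The space $D$ is positive definite. The planes $J\supset I$ correspond to the primitive isotropic vectors $\ell\in N$ in the closure of $C$.

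For $\mu\in(L^\vee/L)^d$ let $\mu_I\subset W^d$ be the image of $(\mu+L^d)\cap(I^\perp)^d$. It is empty or a coset of $N^d$. Define $\mu_J\subset D^d$ in the same way.

By a \emph{fan} we mean a complete admissible cone decomposition that is smooth and projective, and in which no cone has two isotropic rays. Any finite set of orbits of rational polyhedral cones is subdivided by some fan \cite{AMRT,Pink}, and this supplies all the refinements used below. A cone is \emph{inner} if it meets $C$.

A fan determines a compactification $\overline M$. At each $I$ it also determines a toric variety, locally of finite type, with orbit closures $X_\sigma$. When $\sigma$ is inner, $X_\sigma$ is compact, and a neighborhood of it is \'etale over $\overline M(\C)$. The boundary strata are of two kinds.
\begin{itemize}
\item The \emph{toric strata} are finite quotients of the torus orbits of inner cones.
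\item The \emph{Kuga--Sato stratum} of $J$ is a finite quotient of $K_J=E\otimes N_J$, where $E$ is the universal elliptic curve over a modular curve. Its closure $B_J$ is a smooth divisor, given by $X_\ell$ in the toric chart. The $B_J$ are pairwise disjoint.
\end{itemize}
The bundle $\omega$ extends canonically. It is trivial on the compact $X_\sigma$, and on $B_J$ it comes from the Hodge bundle of the modular curve.

Near a toric stratum, only vectors $x\perp I$ contribute to a given special divisor $Z(t,\mu)$. Indeed, the Hodge norm of $x$ is constant on its divisor, while that of a generator of $L\cap I$ tends to $0$. The branches of $Z(t,\mu)$ are therefore indexed by the $x\in\mu_I$ with $Q(x)=t$, and have equations $\chi^x=\zeta$ for roots of unity $\zeta$. In the same way, the branches near a Kuga--Sato stratum are indexed by the $x\in\mu_J$ with $Q(x)=t$, and are preimages of torsion sections under $x:K_J\to E$.

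The fan is \emph{adapted} to $Z(t,\mu)$ if none of these hyperplanes $x^\perp\subset W_\R$ separates two points of a cone. In that case the branch of $x$ can meet the stratum of $\sigma$ only if $x\perp\sigma$.

\subsection{Integral models: the self-dual case}\label{ss:selfdual}

Suppose that $L$ is self-dual and $n\ge10$, and drop $\mu$ from the notation. For every $J$ we have $L=H\oplus H\oplus N_J$ with $J\subset(H\oplus H)_\Q$. All the modular curves have level one, and $K_J$ extends to $\cK_J=\mathcal E\otimes N_J$ over the moduli stack $\cM_{1,1}$ of elliptic curves over $\Z$.

Let $\cM$ be the smooth integral model, and $\mathcal A$ its Kuga--Satake abelian scheme. For a connected $\cM$-scheme $S$ the special endomorphisms form a positive definite lattice $V(\mathcal A_S)$. Those of norm $t>0$ are parametrized by a generalized Cartier divisor $\cZ(t)\to\cM$, which is flat over $\Z$ and reduced \cite[Propositions 2.4.3 and 3.3.1]{HM}.

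We need the following case of \cite[Theorems 1, 2 and 4.1.5]{Mad}. See \cite[\S8]{HMP} and \cite[\S2]{Tay} for its translation to orthogonal groups and to the level $\mathsf K$. From now on all fans are taken fine enough for it to apply.

\begin{theorem}[Madapusi]\label{thm:mad}
\leavevmode
\begin{enumerate}
\item The stacks $\cM$ and $\overline M$ extend to a smooth proper $\Z$-stack $\Mb$, stratified in the same way as $\overline M$. Its completion along a boundary stratum is a finite \'etale quotient of the completion of the toric scheme over $\Z$ along an orbit, or of a line bundle over $\cK_J$ along the zero section. These charts extend the complex ones. Over $\Z_{(p)}$, at any level that is hyperspecial at $p$, the compactification depends only on the cone decomposition and not on a symplectic embedding.
\item Let $M^\flat\to M$ be a Shimura subvariety of any level. The normalization of $\Mb$ in $M^\flat$ is a toroidal compactification for the induced cone decomposition. Its strata are flat over $\Z$, and its charts are torus embeddings that map compatibly to the charts in \textup{(1)}. Refining the decomposition gives compactifications with the same properties.
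\end{enumerate}
\end{theorem}

The bundle $\omega$ extends to $\Mb$. The complete local ring at a geometric point of the boundary is
\begin{equation}\label{eq:local}
R=R_0[[q_1,\dots,q_j]],
\end{equation}
where $R_0$ is the complete local ring of the stratum and $q_1\cdots q_j=0$ is the boundary. At a point of the toric stratum of $\sigma$, a \emph{label} is a vector $x\in N\cap\sigma^\perp$, and we put $g_x=\chi^x-1$. At a point of a Kuga--Sato stratum a label is a vector $x\in N_J$, and $g_x$ is a local equation for the kernel of $x:\cK_J\to\mathcal E$. In both cases $g_x\in R_0$. The next result should be compared with the local equations in \cite[\S2]{Tay}.

\begin{proposition}\label{prop:divisor}
For a fan adapted to $Z(t)$, the stack $\cZ(t)$ extends to a generalized Cartier divisor $\Zb(t)\to\Mb$ with normal bundle $\omega^{-1}$. Its pullback to $\Spec(R)$ is the disjoint union of the schemes $\Spec(R/g_x)$, over the labels $x$ with $Q(x)=t$. Inner products of special endomorphisms are equal to the inner products of their labels.
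\end{proposition}

\begin{proof}
In characteristic $0$ the local description is that of \S\ref{ss:complex}. Suppose the residue characteristic is $p$, and let $U\subset\Spec(R)$ be the complement of the boundary. Apply Theorem \ref{thm:mad}(2) to the Shimura varieties that make up $Z(t)$. Since their strata are flat, the closure of every irreducible component of $\cZ(t)_U$ contains a characteristic $0$ point of $\Spec(R_0)$. The description at that point shows that some $g_x$ vanishes on the component.

Fix a prime $p'\ne p$. The monodromy of the local system $V\otimes\Q_{p'}$ on $U$ lies in the unipotent radical of the cusp, so it is trivial on $I^\perp/I$, respectively $J^\perp/J$. On the component just considered, the realization of the universal special endomorphism lies in $I^\perp$, respectively $J^\perp$, and reduces to $x$. Thus $x$ is a locally constant function on $\cZ(t)_U$, and it computes inner products.

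Let $\cZ_x$ be the locus where this function equals $x$. Two special endomorphisms with the same label differ by one of norm $0$, so they are equal. Hence the finite unramified map $\cZ_x\to U$ is a closed immersion. Both $\cZ_x$ and $\{g_x=0\}\cap U$ are reduced, and the first lies in the second. Every component of $\Spec(R/g_x)$ contains a characteristic $0$ point of $\Spec(R_0)$, since $R_0/g_x$ is flat over $\Z$. So the two subschemes are equal.

Define $\Zb(t)$ by taking the integral closure of $\mathcal O_{\Mb}$ in the direct image of $\mathcal O_{\cZ(t)}$. As $R_0/g_x$ is reduced, $R/g_x$ is integrally closed in its localization at $q_1\cdots q_j$. This gives the local description.

On $\cZ(t)$, the obstruction to deforming a special endomorphism identifies the normal bundle with $\omega^{-1}$ \cite[proof of Proposition 2.4.3]{HM}. Over $\C$ the obstruction is the pairing of $x$ with the tautological line. In the charts this agrees to first order with a unit times $g_x$, so the isomorphism extends over the boundary of the generic fiber. What remains has codimension two in the Cohen--Macaulay stack $\Zb(t)$, so it extends everywhere.
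\end{proof}

\subsection{Integral models: the general case}\label{ss:general}

Now let $L$ be arbitrary. A \emph{complement} of $L$ is a positive definite even lattice $\Lambda$ together with an isomorphism $L^\vee/L\cong\Lambda^\vee/\Lambda$ that changes the sign of $Q$. We use this isomorphism as an identification. Gluing along it gives a self-dual lattice $L^\sharp\supset L\oplus\Lambda$ of signature $(n^\sharp,2)$. Complements exist \cite[Appendix B]{HM}, and we may add copies of $E_8$ to them. We always assume $n^\sharp\ge10$. Objects attached to $L^\sharp$ are marked with $\sharp$.

Let $\cM$ be the normalization of $\cM^\sharp$ in $M$. For a sufficiently fine fan of $L$, let $\Mb$ be its compactification from Theorem \ref{thm:mad}(2). It comes with a morphism $f:\Mb\to\Mb^\sharp$, and we put $\omega=f^*\omega^\sharp$. At primes where $L$ is maximal, this construction of $\cM$ is the one of \cite{AGHMP,HMP}.

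By normality, the embedding of $\Lambda$ in the special endomorphisms of $\mathcal A^\sharp$ over $M$ extends over $\cM$. For $\mu\in L^\vee/L$ choose $\lambda\in\mu+\Lambda$, and define an $\cM$-stack by
\[
\cZ(t,\mu)(S)=\{x\in V(\mathcal A^\sharp_S)_\Q:\ x\perp\Lambda,\ Q(x)=t,\ x+\lambda\in V(\mathcal A_S^\sharp)\}.
\]
It does not depend on $\lambda$. Orthogonal projection to $\Lambda_\Q$ gives
\begin{equation}\label{eq:decomp}
\cZ^\sharp(t^\sharp)\times_{\cM^\sharp}\cM=\bigsqcup_{\mu}\ \bigsqcup_{\lambda\in\mu+\Lambda}\cZ(t^\sharp-Q(\lambda),\mu).
\end{equation}
We have $\cZ(0,0)=\cM$. Every other $\cZ(t,\mu)$ is a generalized Cartier divisor, because its local equations are nonzero in the generic fiber. Over $\Z[\Sigma^{-1}]$ these are the special divisors of \cite{HM}, by Proposition 2.4.7 of that paper.

Take the fan of $L^\sharp$ adapted to $Z^\sharp(t^\sharp)$, and pull $\Zb^\sharp(t^\sharp)$ back to $\Mb$. The local rings of $\Mb$ again have the form \eqref{eq:local}, and each branch of the pullback has the form
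\begin{equation}\label{eq:branch}
\Spec\big((R_0/g)[[q_1,\dots,q_j]]\big),\qquad g\in R_0 .
\end{equation}
The complement of the boundary in such a scheme is connected and schematically dense. So \eqref{eq:decomp} extends over $\Mb$, and defines stacks $\Zb(t,\mu)$. Their branches are the closures of the connected components of $\cZ(t,\mu)_U$. They are therefore determined by $\cZ(t,\mu)$, and their formation commutes with refinement of the fan. The same description applies to their fiber products, on which the matrix $Q(x)$ thus extends to a locally constant function.

\begin{remark}
In contrast with \cite{HM}, the divisor $\cZ(0,\mu)$ can be nonempty for $\mu\ne0$. If $\mu$ has prime order $p$ and is represented by a vector of $I$, it has a branch $\zeta_p-1=0$ at that cusp. These vertical divisors occur in the constant term of our generating series.
\end{remark}

\begin{proposition}\label{prop:independence}
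Any two complements define the same $\cM$, $\omega$ and $\cZ(t,\mu)$, with the same inner products. For all sufficiently fine fans they define the same $\Mb$, $\omega$ and $\Zb(t,\mu)$.
\end{proposition}

\begin{proof}
The generic fibers agree, so the two constructions agree away from finitely many primes. This set of primes does not grow when the fan is refined. We may therefore work over $\Z_{(p)}$ for a single $p$.

Replacing $\Lambda$ by $\Lambda\oplus E_8$ changes nothing. Indeed, $\cM^\sharp$ is finite over the model of $L^\sharp\oplus E_8$, the bundle $\omega$ is preserved, and the lattice of special endomorphisms acquires a direct summand $E_8$ \cite[\S2.2 and \S2.4]{HM}. The compactifications match by the last sentence of Theorem \ref{thm:mad}(1).

So let $\Lambda_1$ and $\Lambda_2$ be complements of the same rank. By \cite[Theorem 1.14.2]{Nik} there is an isometry $\Lambda_1\oplus H\cong\Lambda_2\oplus H$ inducing the identity on $L^\vee/L$. The lattices $E_8$ and $H^4$ are isometric at every finite prime. After adding $E_8$ once more, the Hasse principle and weak approximation therefore give an isometry $\Lambda_{1,\Q}\cong\Lambda_{2,\Q}$ that identifies the two complements at $p$.

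Now $L_1^\sharp$ and $L_2^\sharp$ lie in one quadratic space and agree at $p$. Both maps from $M$ factor through the Shimura variety of level $\mathsf K_1^\sharp\cap\mathsf K_2^\sharp$. Its canonical model over $\Z_{(p)}$ is finite \'etale over both $\cM_i^\sharp$, and its compactifications for fine fans can be built from either one. This identifies the normalizations and the bundles $\omega$.

On that model the two Kuga--Satake schemes are related by a prime-to-$p$ quasi-isogeny that preserves special quasi-endomorphisms. So the two integrality conditions on $x+\lambda$ agree at $p$. At a prime $p'\ne p$, both say that the realization of $x$ lies in $\mu+L_{p'}$.
\end{proof}

Call a fan of $L^\sharp$ \emph{compatible with $L$} if, at every cusp of $M$, the cone $C$ is a union of relative interiors of its cones. Since $N=N^\sharp\cap W$, those cones form a fan of $L$. For this fan $f$ is finite, and it is transverse to the strata in the generic fiber. A refinement of the fan of $L^\sharp$ gives morphisms $\pi^\sharp$ and $\pi$ from the new compactifications to the old, and a morphism $f'$ between the new ones. We have
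\begin{equation}\label{eq:basechange}
f^*\pi_*^\sharp=\pi_*f'^*,
\end{equation}
because the charts show that $\cM$ is dense in the fiber product of $f$ and $\pi^\sharp$.

\subsection{Corrected cycle classes}\label{ss:classes}

For any $Y\to\Mb$, the refined Gysin map of $\Zb(t,\mu)$ sends classes on $Y$ to classes of one dimension less on $Y\times_{\Mb}\Zb(t,\mu)$. For $(t,\mu)=(0,0)$ we use multiplication by $c_1(\omega^{-1})$ in its place.

\begin{definition}
Let $t_1,\dots,t_d$ be the diagonal entries of $T$, and choose a refinement of the fan on which the $\Zb(t_i,\mu_i)$ are defined. Apply their $d$ Gysin maps to the fundamental class. Restrict the result to the open and closed substack $\Zb(T,\mu)$ of their fiber product on which $Q(x)=T$. Its pushforward to $\Mb$ is the class $\Cb(T,\mu)$.
\end{definition}

By the projection formula the refinement does not matter, and the classes are compatible with pushforward between different fans. Clearly $\Cb(T,-\mu)=\Cb(T,\mu)$, and the class is zero unless $T\ge0$.

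On $\cM_{\Z[\Sigma^{-1}]}$ the construction agrees with that of \cite[\S5.1]{HM}, which intersects the same divisors in $G$-theory. Indeed, the derived product of an integral substack with a branch of a divisor is their proper intersection, or else it is $[\mathcal O]-[\omega]$ on the substack. Modulo classes of smaller dimension this is the Gysin map. The next proposition completes the proof of Theorem \ref{thm:classes}.

\begin{proposition}\label{prop:naive}
In the generic fiber, $\Cb(T,\mu)$ is $c_1(\omega^{-1})^{d-\rank(T)}$ times the Zariski closure of $Z(T,\mu)$. If $L$ is self-dual and $n\ge3d+4$, the same holds on $\Mb$.
\end{proposition}

\begin{proof}
Let $r=\rank(T)$. A change of basis in $\GL_d(\Z)$ takes $T$ to $\mathrm{diag}(T_0,0)$ with $T_0$ of size $r$. In both cases of the proposition, $\Zb(T,\mu)$ is then empty or isomorphic to some $\Zb(T_0,\mu_0)$. This stack has pure codimension $r$, and all its components meet $M$. For the second case, see \cite[Proposition 3.3.1]{HM} and Proposition \ref{prop:divisor}. It is thus a local regular immersion with normal bundle $(\omega^{-1})^{\oplus r}$. The excess intersection formula multiplies its class by the part of degree $d-r$ of $c(\omega^{-1})^d/c(\omega^{-1})^r$, which is $c_1(\omega^{-1})^{d-r}$.
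\end{proof}

\begin{proposition}\label{prop:pullback}
For a fan of $L^\sharp$ compatible with $L$,
\[
f^*\Cb^\sharp(T^\sharp)=\sum_{\mu\in(L^\vee/L)^d}\ \sum_{\lambda\in\mu+\Lambda^d}\Cb(T^\sharp-Q(\lambda),\mu).
\]
\end{proposition}

\begin{proof}
By \eqref{eq:basechange} we may refine the fan. On each piece of the extension of \eqref{eq:decomp}, the Gysin map of $\Zb^\sharp(t^\sharp)$ is the operation attached above to that piece. For the pieces $\Zb(0,0)$ this holds because the normal bundle is $\omega^{-1}$. Compose $d$ of these identities and use $Q(x+\lambda)=Q(x)+Q(\lambda)$.
\end{proof}

\section{Cycles on the boundary}\label{s:boundary}

Let $P^k(D)\subset\bigwedge^kD\otimes\bigwedge^kD$ be the span of the tensors $\xi\otimes\xi$ with $\xi$ decomposable. These spaces form a commutative graded algebra $P(D)$. Let $\Omega=\sum e_a\otimes e_a\in P^1(D)$, where $e_a$ runs over an orthonormal basis of $D_\R$.

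For $k\le\dim D$ the representation $P^k(D)$ of $\GL(D)$ is irreducible. By classical invariant theory it is the space of $\SL_2$-invariants in $\bigwedge^{2k}(\Q^2\otimes D)$, which is the cohomology in degree $2k$ of a fiber of $K_J$.

In \S\ref{ss:taut} and \S\ref{ss:numerical} we assume that $L$ is self-dual and $n\ge3d+4$.

\subsection{Tautological classes}\label{ss:taut}

For $\eta\in N_J$ let $\theta(\eta)\in\CH^1(\cK_J)$ be the pullback of the zero section under $\eta:\cK_J\to\mathcal E$.

\begin{lemma}\label{lem:kuga}
The ring generated by the classes $\theta(\eta)$ maps isomorphically to $P(D)$ under restriction to the cohomology of a fiber. If $\eta_1,\dots,\eta_k$ are linearly independent, this ring contains every irreducible component of their common kernel.
\end{lemma}

\begin{proof}
The Hodge bundle on $\cM_{1,1}$ is torsion. Hence $\theta(\eta)^2=0$, and $\theta$ is a quadratic function of $\eta$ by the theorem of the cube. It follows that $\theta(\eta_1)\cdots\theta(\eta_k)$ is a polynomial function of the tuple $\eta$ that transforms under $\GL_k$ by $\det^2$. Such a function is linear in $\xi\otimes\xi$, where $\xi=\eta_1\wedge\dots\wedge\eta_k$. So $P^k(D)$ surjects onto the degree $k$ part of the ring. The composite map to the cohomology of a fiber is nonzero and $\GL(D)$-equivariant, hence injective.

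Let $\eta'$ be a basis for the saturation of the span of $\eta$. Each component of $\ker(\eta)$ is the image of a translate of $\ker(\eta')$ by an $m$-torsion section, defined over a finite cover of $\cM_{1,1}$. This translation fixes the classes $\theta(\eta_i')=m^{-2}\theta(m\eta_i')$. So the component is a multiple of their product.
\end{proof}

Let $\mathcal Y\subset\Mb$ be a closed union of boundary strata. A cycle class on $\mathcal Y$ is \emph{tautological} if, for each Kuga--Sato stratum in $\mathcal Y$, its pullback to $\cK_J$ lies in the ring of Lemma \ref{lem:kuga}. Let
\[
\mathrm{Taut}^d\subset\CH^d(\Mb)
\]
be the image of the tautological classes on the whole boundary. The bundle $\omega$ is torsion on $\cK_J$, since this holds in the generic fiber and all fibers over $\Z$ are integral. Therefore $c_1(\omega)\cdot\mathrm{Taut}^{d-1}\subset\mathrm{Taut}^d$.

The proof of the next lemma is modeled on Totaro's treatment of linear varieties \cite{Tot}.

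\begin{lemma}\label{lem:inject}
The tautological classes on $\mathcal Y$ inject into $H_*(\mathcal Y(\C),\Q)$.
\end{lemma}

\begin{proof}
We use induction on the number of strata. Let $\mathcal S\subset\mathcal Y$ be an open stratum, of Kuga--Sato type if there is one, and let $\mathcal Y'$ be its complement. Let $\alpha$ be a tautological class that vanishes in $H_{2k}(\mathcal Y(\C))$. Its restriction to $\mathcal S$ is zero. This follows from Lemma \ref{lem:kuga}, or from the fact that the Chow groups of a split torus over $\Z$ are spanned by its fundamental class. So $\alpha$ comes from a tautological class $\alpha'$ on $\mathcal Y'$.

The homology class of $\alpha'$ lies in the image of
\[
H^{\mathrm{BM}}_{2k+1}(\mathcal S(\C))\to H_{2k}(\mathcal Y'(\C)),
\]
and has weight $-2k$, the lowest weight of the target. By strictness it comes from the graded piece of weight $-2k$ of the source. If $\dim\mathcal S(\C)=k+c$, this piece is $\mathrm{gr}^W_{2c}H^{2c-1}(\mathcal S(\C))$.

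For a Kuga--Sato stratum it vanishes. Indeed, $H^{2c-1}(K_J)$ is a sum of Tate twists of groups $H^1(\SL_2(\Z),\Sym^{2i}\Q^2)$. Such a summand has weights $2c-1$ and $2c+2i$, and is zero when $i=0$.

For a toric stratum it vanishes unless $c=1$, and then it is spanned by the logarithmic differentials of norms of characters. These norms are units on $\mathcal S$. Subtracting a combination of their divisors from $\alpha'$ leaves $\alpha$ unchanged and makes $\alpha'$ homologically trivial. In both cases the induction hypothesis gives $\alpha=0$.
\end{proof}

\subsection{A numerical criterion}\label{ss:numerical}

Let $\overline K_J\to B_J$ be the finite cover extending $K_J$. It is fibered over the compactified modular curve, with one degenerate fiber.

A \emph{toric test cycle} is one of the compact varieties $X_\sigma$, with its map to $\overline M(\C)$.

For each $J$ and $1\le k\le d$, choose finitely many primitive sublattices $N'\subset N_J$ of rank $k-1$ such that the tensors $\det N'\otimes\det N'$ span $P^{k-1}(D)$. Refine the fan so that it is compatible with all the lattices $L'=H\oplus H\oplus N'$. The compactified Kuga--Sato variety of $L'$ at $J$ has dimension $k$ and maps to $\overline K_J$. We call it a \emph{horizontal test cycle}.

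\begin{lemma}\label{lem:leray}
Let $k\le d$, and suppose that $\beta\in H^{2k}(\overline K_J)$ has degree zero on all $k$-dimensional toric test cycles in $\overline K_J$. Then $\beta$ vanishes on every fiber. If moreover $\beta|_{K_J}=0$, and $\beta$ has degree zero on the $k$-dimensional horizontal test cycles, then $\beta=0$.
\end{lemma}

\begin{proof}
The homology of a smooth complete toric variety is spanned by orbit closures. So $\beta$ vanishes on a smooth proper cover of the degenerate fiber. By \cite[Proposition 8.2.7]{Del} it vanishes on that fiber, hence on nearby fibers, hence on all of them.

Let $R^i$ be the direct images of $\Q$ on the compactified modular curve. By the local invariant cycle theorem, $H^1(R^{2k-1})$ injects into the corresponding group for the open curve. If $\beta|_{K_J}=0$, the Leray spectral sequence therefore shows that $\beta$ comes from $H^2(R^{2k-2})$. This group is the space of monodromy coinvariants. So $\beta$ is the pushforward of an element of $P^{k-1}(D)$ from a smooth fiber. Its degrees on the horizontal test cycles are, up to a constant, the pairings of that element with the tensors $\det N'\otimes\det N'$.
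\end{proof}

\begin{proposition}\label{prop:numerical}
The space $\mathrm{Taut}^d$ is finite-dimensional. An element of it vanishes if it has degree zero on all $d$-dimensional toric and horizontal test cycles.
\end{proposition}

\begin{proof}
The first claim follows from Lemma \ref{lem:inject}. Let $\alpha$ be a tautological class on the boundary $\partial$, and let $\beta\in H^{2d}(\overline M(\C))$ be its cohomology class. Suppose that $\beta$ has degree zero on the test cycles.

The restriction of $\beta$ to a smooth fiber of $K_J$ is the product of $\alpha|_{K_J}\in P^{d-1}(D)$ with the class of the normal bundle, which is anti-ample on the fiber. This restriction vanishes by Lemma \ref{lem:leray}. By hard Lefschetz on the fiber, $\alpha$ vanishes on $\cK_J$. Hence $\alpha$ is supported on the toric strata.

It follows that $\beta\cdot c_1(\omega)=0$ and $\beta|_{K_J}=0$. By Lemma \ref{lem:leray}, $\beta$ vanishes on every $\overline K_J$. It also vanishes on every compact $X_\sigma$, so it is killed by all boundary divisors. As the fan is projective, some combination of $\omega$ and boundary divisors is ample. Since $2d<n$, hard Lefschetz gives $\beta=0$.

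The boundary of the Baily--Borel compactification has codimension $n-1$. So its intersection cohomology agrees with $H^i(M(\C))$ for $i<n-1$. By the decomposition theorem, $H^{2d-1}(\overline M(\C))\to H^{2d-1}(M(\C))$ is therefore surjective. Equivalently, $H_{2n-2d}(\partial(\C))$ injects into $H^{2d}(\overline M(\C))$. Now Lemma \ref{lem:inject} gives $\alpha=0$.
\end{proof}

\subsection{Extending classes from a Kuga--Sato stratum}\label{ss:extend}

Let $L$ be arbitrary again. We regard a cycle on $\overline M_{\overline\Q}$ as a cycle on $\Mb$ by averaging its Galois conjugates and taking the Zariski closure.

We first fix coordinates. At a cusp $I$, let $\HH=\{u\in C:[u,u]=-1\}$ be hyperbolic space. Given the vector $\ell$ of a plane $J\supset I$, choose an isotropic $\ell'\in W$ with $[\ell,\ell']=-1$. Identify $D$ with the orthogonal complement of $\ell$ and $\ell'$. For $w,b\in D_\R$ put
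\[
\ell'_w=\ell'+w+Q(w)\ell,\qquad b_w=b+[b,w]\ell .
\]
The formula $u=y^{-1}\ell_w'+\frac y2\ell$, with $y>0$, gives upper half-space coordinates $(w,y)$ on $\HH$.

Write $\Delta(\rho_0,\dots,\rho_k)$ for the oriented geodesic simplex whose vertices lie on the rays of the $\rho_i$. Write $\Delta_D(\rho_0,\dots,\rho_k)$ for its projection to $D_\R$, which is an affine simplex. Let $\langle\ ,\ \rangle$ be the determinant pairing on exterior powers. We regard an element of $P^k(D)$ as a $k$-form on $D_\R$ with values in $\bigwedge^kW_\R$, by extending the rule $b\otimes b'\mapsto[b,dw]\otimes b'_w$ multiplicatively.

We will use two facts from \cite{FS}. Let $Z$ be a compact $k$-cycle in a smooth toric variety. For a $k$-dimensional cone $\sigma$ put $c(\sigma)=\deg(Z\cdot X_\sigma)$, and let $\rho_\sigma$ be the wedge of its primitive generators, in a chosen order. The first fact is the \emph{balancing condition}: the sum of $c(\sigma)\rho_\sigma$ over the cones with a given facet, ordered compatibly with that facet, is zero. The second is the \emph{displacement rule}: if $x_1,\dots,x_k$ are independent characters and $\rho_0$ is a very general real vector, then
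\begin{equation}\label{eq:displace}
\deg\big(Z\cdot\overline{\{\chi^{x_1}=\dots=\chi^{x_k}=1\}}\big)=\sum_{(\rho_0+\sigma)\cap x^\perp\ne\emptyset}c(\sigma)\,|\langle x_1\wedge\dots\wedge x_k,\rho_\sigma\rangle| .
\end{equation}
The cones in this sum are those for which $x^\perp$ crosses the simplex spanned by $\rho_0$ and $\sigma$. The sign of the crossing is the sign of $\langle x_1\wedge\dots\wedge x_k,\rho_\sigma\rangle$.

Let $\Kb_J$ be the normalization of $\Mb$ in a model of $K_J$ over a number field. If $L$ is self-dual we take the field to be $\Q$. Let $\mathrm{pr}$ denote the orthogonal projection $D^\sharp\to D$, and also the induced map $P(D^\sharp)\to P(D)$.

\begin{lemma}\label{lem:kernel}
Take a fan of $L^\sharp$ compatible with $L$. Let $\eta\in(N_J^\sharp)^k$ be linearly independent, and suppose $\mathrm{pr}(\eta)=(\eta',0)$ with $\eta'$ linearly independent of length $k'$. For sufficiently divisible $m$, the closure of $\ker(m\eta)$ in $\Kb_J^\sharp$ pulls back to $c_1(\omega^{-1})^{k-k'}$ times the closure of $\ker(m\eta')$ in $\Kb_J$.
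\end{lemma}

\begin{proof}
As in \eqref{eq:basechange} we may refine the fan, so assume it is adapted to the divisors $Z^\sharp(Q(m\eta_i))$. By Proposition \ref{prop:divisor}, the closure of each $\ker(m\eta_i)$ is a Cartier divisor with normal bundle $\omega^{-1}$. These divisors intersect properly in the closure of $\ker(m\eta)$.

The map $K_J\to K_J^\sharp$ is the natural inclusion followed by a torsion translation, which we may assume is killed by $m$. So the last $k-k'$ divisors contain the image of $\Kb_J$, and each contributes $c_1(\omega^{-1})$. On any stratum that they all meet, the first $k'$ divisors are given by independent homomorphisms to $\mathcal E$ or to $\mathbb G_m$. Their intersection there has codimension $k'$ in every fiber over $\Z$. So it is the closure of $\ker(m\eta')$.
\end{proof}

For linearly independent $\eta\in(N_J^\vee)^k$, let $A(\eta)$ be the pushforward to $\Mb$ of the closure of $\ker(\eta)$, divided by the degree of $K_J$ over the stratum. The stabilizer of $J$ in $\Gamma$ acts on $P(D)$ through a finite group. Its fixed vectors will be called \emph{invariant}. For divisors, the limit taken in the next proposition is related to the b-divisor of \cite{BKK}.

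\begin{proposition}\label{prop:gamma}
For $k<d$ there is a unique linear map $\gamma\mapsto[\gamma]$ from $P^k(D)_\R$ to $\CH^{k+1}(\Mb)_\R$ such that, for $\xi=\eta_1\wedge\dots\wedge\eta_k\neq0$,
\[
[\xi\otimes\xi]=\lim_{m=j!\to\infty}m^{-2k}A(m\eta).
\]
The limit is taken in a finite-dimensional subspace. The map commutes with pushforward between fans, and has the following properties.
\begin{enumerate}
\item Suppose that $n^\sharp\ge3d+4$ and that the fan of $L^\sharp$ is compatible with $L$. If $\gamma^\sharp$ is invariant, then $f^*[\gamma^\sharp]=\sum[\mathrm{pr}(\gamma^\sharp)]$. The sum runs over the cusps of $M(\C)$ above the given cusp of $M^\sharp$.
\item Suppose that $L$ is self-dual, $n\ge3d+4$, and $\gamma$ is invariant. Then the limit exists already on $B_J$. Its degree on a compact $k$-cycle $Z\subset X_\ell$ is
\begin{equation}\label{eq:gammadeg}
\sum_{\sigma}c(\sigma)\int_{\Delta_D(\rho_0,\rho_1,\dots,\rho_k)}\langle\gamma,\rho_1\wedge\dots\wedge\rho_k\rangle .
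\end{equation}
Here $\sigma$ runs over the cones with generators $\ell,\rho_1,\dots,\rho_k$, the number $c(\sigma)=\deg(Z\cdot X_\sigma)$ is computed in $X_\ell$, and $\rho_0\in C$ is very general.
\end{enumerate}
\end{proposition}

\begin{proof}
The cycles $A(m\eta)$ are compatible with pushforward, so we may refine the fan. Begin with $L$ as in (2). The $A(m\eta)$ are tautological classes on the closure of $B_J$. By Lemmas \ref{lem:kuga}, \ref{lem:inject} and \ref{lem:leray}, such classes form a finite-dimensional space and are determined by their degrees on test cycles. It suffices to show that these degrees, divided by $m^{2k}$, converge to linear functions of $\xi\otimes\xi$. The pullback of $A(m\eta)$ to $\overline K_J$ is an average over the finite group, so we may work with the closure of $\ker(m\eta)$.

In $X_\ell$ this closure is the sum, over $a\in\Z^k$, of the closures of the loci $\chi^{m\eta_i+a_i\ell}=1$. We have $m\eta_i+a_i\ell=m\eta_{i,w}$ at the points $w$ with $[\eta_i,w]=a_i/m$. Apply \eqref{eq:displace} to each locus and divide by $m^{2k}$. The result is a Riemann sum, of mesh $1/m$ in the coordinates $[\eta_i,w]$, for \eqref{eq:gammadeg} with $\gamma=\xi\otimes\xi$.

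On a horizontal test cycle we apply Lemma \ref{lem:kernel} to $L'\subset L$, after a change of basis in $\GL_k(\Z)$. There $k'<k$, and $\omega$ is a multiple of the class of a fiber. So the degree is $O(m^{2k-2})$, and the limit is $0$. This proves existence for such $L$, together with (2).

For general $L$, choose a complement with $n^\sharp\ge3d+4$. Every tuple in $N_J^\vee$ lifts to $N_J^\sharp$. The argument just given applies equally on $\Kb_J^\sharp$, and we pull the limit back to $\Kb_J$. Lemma \ref{lem:kernel} with $k'=k$ shows that the limit for $L$ exists. With $k'<k$ it shows that the pullback is $0$. Thus the pullback of the limit attached to $\xi\otimes\xi$ is always the limit attached to $\mathrm{pr}(\xi\otimes\xi)$. Taking $\xi\in\bigwedge^kD$ proves linearity for $L$. Claim (1) follows, because the divisor $f^*B_J^\sharp$ is horizontal and has multiplicity one along each $B_J$ in it.
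\end{proof}

\section{The boundary correction}\label{s:theta}

In this section $L$ is arbitrary, and $I$ is a zero-dimensional cusp.

\subsection{Theta series on hyperbolic space}

We multiply differential forms on $\HH$ with values in $\bigwedge W_\R$ by wedging the forms and wedging the vectors, with no further sign. In particular $W_\R$-valued $1$-forms, such as $du$, commute with each other. For $x\in W_\R^d$ and $v$ positive definite, put $s_i=[x_i,u]$ and $x_i^\perp=x_i+s_iu$. Set
\begin{gather*}
\mathsf g(x,v)=\det(2v)^{1/2}\exp\Big(-2\pi\sum v_{ij}s_is_j\Big),\\
\alpha=\sum v_{ij}\,ds_i\otimes x_j^\perp,\qquad\beta=\sum v_{ij}\,s_i\,x_j^\perp .
\end{gather*}
Define a $d$-form and a $(d-1)$-form with values in $\bigwedge^dW_\R$ by
\begin{align*}
\varphi(x,v)&=\frac{\mathsf g(x,v)}{\det v}\sum_{k=0}^d\frac{\alpha^k}{k!}\Big(\frac{-du}{4\pi}\Big)^{d-k},\\
\psi(x,v)&=-\frac{\mathsf g(x,v)}{2\det v}\sum_{k=0}^{d-1}\Big(\beta+\frac{d-k}{4\pi}\,u\Big)\frac{\alpha^k}{k!}\Big(\frac{-du}{4\pi}\Big)^{d-1-k}.
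\end{align*}
The form $\varphi$ is a Kudla--Millson form with local coefficients, of the kind introduced by Funke and Millson \cite{FM1}, who found such forms on the Borel--Serre boundary \cite{FM2}. Our use of $\psi$ imitates the construction of Green forms by Garc\'ia and Sankaran \cite{GS}.

Write $\varphi_{T,\mu}(v)$ and $\psi_{T,\mu}(v)$ for the sums of these forms over all $x\in\mu_I$ with $Q(x)=T$.

\begin{lemma}\label{lem:forms}
We have $r\,\partial_r\varphi(x,rv)=-d\psi(x,rv)$. The series
\[
\Theta(\tau)=\sum_{T,\mu}\varphi_{T,\mu}(v)\otimes\phi_\mu^*\cdot q^T
\]
transforms with weight $1+\frac n2$ and representation $\omega_{L,d}^*$.
\end{lemma}

\begin{proof}
For $A\in\GL_d(\R)$ we have
\begin{equation}\label{eq:cov}
\varphi(xA,v)=|\det A|\,\varphi(x,Av\,{}^tA),
\end{equation}
and likewise for $\psi$. When $v$ is diagonal, with entries $v_i$,
\begin{equation}\label{eq:prod}
\varphi(x,v)=\prod_i\varphi(x_i,v_i),\qquad\psi(x,v)=\sum_i\psi(x_i,v_i)\prod_{j\ne i}\varphi(x_j,v_j).
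\end{equation}
For $d=1$, the form $\varphi$ is the differential of the function $\big(\int_0^s\mathsf g\big)x-\mathsf g\,u/(4\pi v)$. Applying $v\,\partial_v$ to this function gives $-\psi$. The first claim follows from \eqref{eq:cov} and \eqref{eq:prod}.

For $d=1$, the components of $\varphi(x,1)e^{-2\pi Q(x)}$ in an orthonormal basis of $u^\perp$ are the Gaussian of the majorant of $u$ times the Hermite polynomials $\sqrt2\,(x_ax_b-\delta_{ab}/4\pi)$. They have weight $\frac{n-2}2+2$. For general $d$ the corresponding function has this weight under each factor of $\mathrm U(1)^d$, and is invariant under $\mathrm{SO}(d)$. These groups generate $\mathrm U(d)$, so the theta series has weight $1+\frac n2$. Finally, the map sending $\phi_\mu$ to the characteristic function of $\mu_I$ is integration over $I(\A_f)^d$, which intertwines the Weil representations of $V$ and $W$.
\end{proof}

For a one-dimensional cusp $J$, define an invariant element of $P^{d-1}(D)_\R$ by
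\begin{equation}\label{eq:gammaJ}
\gamma_J(T,\mu,v)=\frac1{4\pi\det v}\sum_{\substack{x\in\mu_J\\Q(x)=T}}\ \sum_{k=0}^{d-1}\frac1{k!}\Big(\sum v_{ij}\,x_i\otimes x_j\Big)^k\Big(\frac{-\Omega}{4\pi}\Big)^{d-1-k}.
\end{equation}

\subsection{Estimates}

The estimates below are locally uniform in $\tau$. They also hold, with the same proofs, for all derivatives in $\tau$. The letter $c$ denotes a positive constant.

Use the coordinates $(w,y)$ at an isotropic vector $\ell$, and put $\nu=\frac y2\ell-y^{-1}\ell'_w$. If $d=1$ and $x=\bar x+a\ell$ with $\bar x\in D_\R$, then $s=([\bar x,w]-a)/y$ and
\begin{equation}\label{eq:cusp}
\begin{aligned}
\varphi(x,v)&=\frac{\mathsf g}y\Big(([\bar x,dw]-s\,dy)\otimes(\bar x_w-s\nu)-\frac{\Omega+dy\otimes\nu}{4\pi v}\Big),\\
\psi(x,v)&=-\frac{\mathsf g}2\Big(s(\bar x_w-s\nu)+\frac u{4\pi v}\Big).
\end{aligned}
\end{equation}
Let $\|x\|_u^2=\sum_i([x_i,x_i]+2s_i^2)$ be the majorant, and fix a norm $\|x\|$. For $w$ bounded and $y\ge1$, every $x\in\mu_I$ that is not orthogonal to $\ell$ satisfies
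\begin{equation}\label{eq:majorant}
\|x\|_u^2\ge c\,(y^2+\|x\|^2/y^2).
\end{equation}

\begin{lemma}\label{lem:asymp}
Let $w$ be bounded and $y\to\infty$. Up to errors whose sum over $T$, weighted by $|q^T|$, is $O(e^{-cy^2})$, the form $\varphi_{T,\mu}(v)$ is pulled back from $D_\R$, and
\[
\psi_{T,\mu}(v)=\ell'_w\wedge\partial_r\gamma_J(T,\mu,rv)\big|_{r=1}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:majorant} only the tuples $x=\bar x+a\ell$ matter. Here $\bar x\in\mu_J$, and $a$ runs over a coset of $\Z^d$. Poisson summation replaces the sum over $a$ by an integral, with an error of the stated size. For $d=1$, formula \eqref{eq:cusp} gives
\[
\int_\R\varphi\,da=\bar x\otimes\bar x-\frac\Omega{4\pi v},\qquad\int_\R\psi\,da=-\frac{\ell_w'}{4\pi v}.
\]
Now use \eqref{eq:cov} and \eqref{eq:prod}, and note that the $k$th term of \eqref{eq:gammaJ} is homogeneous of degree $k-d$ in $v$.
\end{proof}

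Let $\Delta$ be a geodesic simplex with at most one ideal vertex $\ell$, which is rational. It is the union of a compact set and a cylinder $S\times[y_0,\infty)$, where $S\subset D_\R$ is a simplex or is empty. In an integral of $\varphi_{T,\mu}$ or $\psi_{T,\mu}$ over $\Delta$, the \emph{cuspidal part} is the integral over the cylinder of the terms with $x\perp\ell$. For a cone $\sigma$, let $\Delta_\sigma$ be the simplex of its generators, taken in the order used for $\rho_\sigma$.

\begin{lemma}\label{lem:estimate}
Let $r\ge1$.
\begin{enumerate}
\item If $\sigma$ is an inner cone of dimension $d$, then
\[
\sum_T|q^T|\int_{\Delta_\sigma}|\langle\psi_{T,\mu}(rv),\rho_\sigma\rangle|=O(r^{-1/2}).
\]
\item Let $\dim\Delta=d$ and $e\in\bigwedge^dW_\R$. Outside the cuspidal part of the integral $\int_\Delta\langle\varphi_{T,\mu}(rv),e\rangle$, replacing $\varphi(x,rv)$ by
\begin{equation}\label{eq:thom}
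\mathsf g(x,rv)\,ds_1\cdots ds_d\otimes x_1\wedge\dots\wedge x_d
\end{equation}
causes an error $O(r^{-1/2})$. The resulting sum over $x$ converges uniformly in $r$.
\item The cuspidal part in \textup{(2)} is $O(r^{-1/2})$ if $e=\ell\wedge e'$. Here $e'$ may be any bounded function of $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:cov} we may take $v=1$, at the cost of letting the lattice vary in a compact family. In (1) the terms involving $\beta$ contribute nothing. They take values in $\bigwedge^du^\perp$, while $\rho_\sigma$ is divisible by $u$ along $\Delta_\sigma$.

Consider first the terms outside the cuspidal part. We have
\[
|q^{Q(x)}|\,e^{-2\pi r|s|^2}\le e^{-\pi\|x\|_u^2/2}\,e^{-\pi r|s|^2/2}.
\]
On an $m$-dimensional geodesic simplex, a map given by $m$ linear functions of $u$ either has zero Jacobian or is at most two-to-one. So the integral over a compact piece of $e^{-cr|s|^2}$, against $k$ of the $|ds_i|$ and $m-k$ coordinates of $|du|$, is $O(r^{-k/2})$ uniformly in $x$.

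The $k$th term of $\varphi$ or $\psi$ therefore contributes $O(r^{(k-d)/2})$. The implied constant is a polynomial in $\|x\|$ and $y$, times the maximum of $e^{-\pi\|x\|_u^2/2}$ on the piece. By \eqref{eq:majorant}, these constants can be summed over $x$ and over the pieces $j\le y\le j+1$ of the cylinder. In the term of $\varphi$ with $k=d$, the difference between $x_i^\perp$ and $x_i$ carries a factor $s_i$, which gains $r^{-1/2}$. This proves (2), and proves (1) outside the cuspidal part.

For the cuspidal part, substitute $y=\sqrt r\,h$ in \eqref{eq:cusp}, and use the frame formed by the vectors $b_w$ and $\nu'=\nu/\sqrt r$. Then $\varphi(x_i,r)$ depends on $r$ only through a factor $1/r$ in front of $\Omega$. For fixed $\bar x$ we can thus write
\begin{equation}\label{eq:Xi}
\sum_a\varphi(\bar x+a\ell,r)=\sum_{j\ge0}r^{-j}\,\Xi_j,
\end{equation}
where the coefficients of $\Xi_j$ in this frame do not depend on $r$.

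On the cylinder, each term of $\Xi_j$ is $h^{-d}$ times a Schwartz function of $([\bar x,w]-a)/h$. It is multiplied by $dh$, by $j$ coordinates of $dw$, and by $d-1-j$ of the forms $[\bar x_i,dw]$. Up to a polynomial in $\bar x$, which is absorbed by $|q^{Q(\bar x)}|$, we obtain
\begin{equation}\label{eq:Xibound}
\int_S|\Xi_j|\ll\begin{cases}h^{-1-j}\,dh&\text{if }h\le1,\\e^{-ch^2}\,dh&\text{if }h\ge1.\end{cases}
\end{equation}
The second bound comes from Poisson summation, whose main term does not involve $dh$. The only vector of the frame that pairs nontrivially with $\ell$ is $\nu'$, and $[\nu',\ell]=1/(rh)$. So the integral in (3) is bounded by a multiple of
\[
\sum_jr^{-1-j}\Big(1+\int_{y_0/\sqrt r}^\infty h^{-2-j}\,dh\Big)=O(r^{-1/2}).
\]

In (1), one of the $d$ factors is replaced by a constant times $(\mathsf g/y)\cdot yu/r$. There is one form $[\bar x_i,dw]$ fewer, so the first bound in \eqref{eq:Xibound} becomes $h^{-2-j}dh$. The pairing with $\rho_\sigma$ is $O((1+h)/r)$, because $[yu,\ell]=-1$ and $u\wedge\nu=-\ell\wedge\ell'_w$. This leads to the same estimate.
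\end{proof}

\subsection{Construction of the correction}\label{ss:correction}

For an inner cone $\sigma$ of dimension $d$, let $\mathcal X_\sigma$ be the closure of its stratum, regarded as a cycle on $\Mb$.

\begin{definition}
Put
\[
a_\sigma(T,\mu,v)=\int_1^\infty\int_{\Delta_\sigma}\langle\psi_{T,\mu}(rv),\rho_\sigma\rangle\,\frac{dr}r .
\]
The \emph{boundary correction} $\mathcal R(T,\mu,v)$ is defined by \eqref{eq:R}. The sums there run over the codimension $d$ toric strata and the one-dimensional cusps of $\overline M(\C)$. The class $[\gamma_J]$ is given by \eqref{eq:gammaJ} and Proposition \ref{prop:gamma}.
\end{definition}

The number $a_\sigma$ does not depend on the order of the generators. The classes $\mathcal R(T,\mu,v)$ are even in $\mu$ and span a finite-dimensional space. By Lemma \ref{lem:estimate}, their generating series converges absolutely to a smooth function. They are compatible with pushforward between fans, because $a_\sigma$ is additive under subdivision of $\sigma$, while a stratum whose cone lies in the interior of a cone of larger dimension is contracted.

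For a complement $\Lambda$, define
\[
\vartheta_\Lambda(\tau)=\sum_{\mu\in(L^\vee/L)^d}\ \sum_{\lambda\in\mu+\Lambda^d}q^{Q(\lambda)}\,\phi_\mu .
\]
This is a holomorphic Siegel modular form of weight $\rank(\Lambda)/2$ and representation $\omega_{L,d}$. We denote the pairing of $S_{L,d}^*$ with $S_{L,d}$ by a dot.

\begin{proposition}\label{prop:fullpullback}
If $n^\sharp\ge3d+4$ and the fan of $L^\sharp$ is compatible with $L$, then
\[
f^*\widehat\phi_{L^\sharp}=\widehat\phi_L\cdot\vartheta_\Lambda .
\]
The identity holds separately for the series of the classes $\Cb$ and for the series of the classes $\mathcal R$.
\end{proposition}

\begin{proof}
For the first series this is Proposition \ref{prop:pullback}. For the second, note that
\[
(N^\sharp)^d=\bigsqcup_\mu\mu_I\times(\mu+\Lambda^d),\qquad(N_J^\sharp)^d=\bigsqcup_\mu\mu_J\times(\mu+\Lambda^d).
\]
By transversality and flatness of the strata, $f^*[\mathcal X^\sharp_\sigma]$ is the sum of the classes $[\mathcal X_\sigma]$ above it. On $\HH\subset\HH^\sharp$, the projection of $\psi^\sharp(x+\lambda,v)$ to $\bigwedge^dW_\R$ is $\psi(x,v)$. This proves the identity for the toric terms. In the same way, the term of $x+\lambda$ in \eqref{eq:gammaJ} projects to the term of $x$. So Proposition \ref{prop:gamma}(1) proves it for the remaining terms.
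\end{proof}

\section{Modularity in low codimension}\label{s:low}

In this section $L$ is self-dual and $n\ge3d+4$. We prove Theorem \ref{thm:main} under these assumptions. By pushforward we may refine the fan, so we assume that the horizontal test cycles of \S\ref{ss:numerical} are defined.

\subsection{Modularity modulo the boundary}

\begin{proposition}\label{prop:modtaut}
The image of $\widehat\phi_L$ in $\CH^d(\Mb)/\mathrm{Taut}^d$ is a holomorphic Siegel modular form of weight $1+\frac n2$.
\end{proposition}

\begin{proof}
The classes $\mathcal R$ vanish in the quotient. For $d=1$ the quotient is $\CH^1(\cM)$, and the claim is part of Theorem \ref{thm:HM}.

Let $d\ge2$, and let $T_0\in\Sym_{d-1}(\Q)$ have rank $r$. Given a divisor on the special cycle $\cZ(T_0)\to\cM$, push it forward, take its closure in $\Mb$, and multiply by $c_1(\omega^{-1})^{d-1-r}$. We claim that this defines a homomorphism
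\begin{equation}\label{eq:closuremap}
\CH^1(\cZ(T_0))\to\CH^d(\Mb)/\mathrm{Taut}^d .
\end{equation}
The closure of a principal divisor is rationally equivalent to a combination of boundary components of the closure of $\cZ(T_0)$. By Proposition \ref{prop:divisor}, those that meet a Kuga--Sato stratum come from components of kernels of tuples in $N_J$. They are tautological by Lemma \ref{lem:kuga}, and the others are tautological by definition. This proves the claim.

In \cite[\S4.3]{HM} the special cycles whose matrix has upper left block $T_0$ are realized as classes in $\CH^1(\cZ(T_0))$. By \cite[Corollary 4.3.6]{HM}, their generating series converges and satisfies the transformation law of a Jacobi form of weight $1+\frac n2$ and index $T_0$ under $\widetilde\Gamma_1$. By Proposition \ref{prop:naive}, the map \eqref{eq:closuremap} sends this series to the Fourier--Jacobi coefficient of index $T_0$ of $\sum\Cb(T)q^T$.

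Proposition \ref{prop:naive} also gives $\Cb({}^tATA)=\Cb(T)$ for $A\in\GL_d(\Z)$. As in \cite[\S4.4]{HM}, this supplies the remaining transformation laws of a Jacobi form. A formal series with this invariance, whose Fourier--Jacobi coefficients are Jacobi forms, is a Siegel modular form by the theorem of Bruinier and Raum \cite{BR}.
\end{proof}

\subsection{Degrees on toric test cycles}

Let $\mathfrak c=\sum\Delta\otimes e$ be a finite sum of $d$-dimensional simplices, each with at most one ideal vertex, which is rational. The coefficients $e$ lie in $\bigwedge^dW_\R$. By Lemmas \ref{lem:forms} and \ref{lem:asymp}, the function
\[
F_{\mathfrak c}(\tau)=\sum\int_\Delta\langle\Theta(\tau),e\rangle
\]
is smooth and modular of weight $1+\frac n2$, and its Fourier coefficients $F_{T,\mu}(v)$ are the integrals of $\varphi_{T,\mu}(v)$. This and the next formula hold for any $L$.

Truncate the simplices at height $y$, apply Stokes' theorem to $r\,\partial_r\varphi=-d\psi$, and let $y\to\infty$. The truncation of $\Delta(\ell,\rho_1,\dots,\rho_d)$ has a new face, which is $-\Delta_D(\rho_1,\dots,\rho_d)$ at height $y$. Lemma \ref{lem:asymp} gives the limit of $\psi$ on it. Integrating over $r$, we find that
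\begin{equation}\label{eq:stokes}
\begin{aligned}
F_{T,\mu}(v)={}&\lim_{r\to\infty}F_{T,\mu}(rv)+\int_1^\infty\int_{\partial\mathfrak c}\psi_{T,\mu}(rv)\,\frac{dr}r\\
&+\sum_{\Delta=\Delta(\ell,\rho_1,\dots,\rho_d)}\int_{\Delta_D(\rho_1,\dots,\rho_d)}\langle\ell'_w\wedge\gamma_J(T,\mu,v),e\rangle,
\end{aligned}
\end{equation}
provided that the middle term converges.

\begin{proposition}\label{prop:toric}
The degree of $\widehat\phi_L$ on a $d$-dimensional toric test cycle $Z$ is the Fourier expansion of a smooth modular form of weight $1+\frac n2$.
\end{proposition}

\begin{proof}
Put $c(\sigma)=\deg(Z\cdot X_\sigma)$, computed in the toric chart. Only finitely many of these numbers are nonzero. Choose a very general $\rho_0\in C$, and let
\[
\mathfrak c=\sum_{\sigma}c(\sigma)\,\Delta(\rho_0,\rho_1,\dots,\rho_d)\otimes\rho_1\wedge\dots\wedge\rho_d,
\]
where $\rho_1,\dots,\rho_d$ generate $\sigma$. We show that $F_{\mathfrak c}$ is the degree in question by matching the three terms of \eqref{eq:stokes}.

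By Lemma \ref{lem:estimate}, the limit may be computed term by term from \eqref{eq:thom}. As $r\to\infty$ the Gaussian concentrates on $x^\perp$. The term of $x$ therefore tends to zero unless $x$ is linearly independent and $x^\perp$ meets $\HH$, that is, unless $T>0$. When $T>0$ it tends to the right side of \eqref{eq:displace}, and the sum over $x$ is the degree on $Z$ of the closure of $Z(T)$. For other $T$ the degree of $\Cb(T)$ is zero, since $\omega$ is trivial on $Z$. So the first term is the degree of $\Cb(T)$.

By the balancing condition the faces of $\mathfrak c$ containing $\rho_0$ cancel. Thus $\partial\mathfrak c=\sum c(\sigma)\Delta_\sigma\otimes\rho_\sigma$, summed over the inner cones. The second term is $\sum c(\sigma)a_\sigma$, which is the degree of the toric part of $\mathcal R$.

A simplex with an ideal vertex can be written as
\[
\Delta(\rho_0,\ell,\rho_2,\dots,\rho_d)\otimes\ell\wedge e'=-\Delta(\ell,\rho_0,\rho_2,\dots,\rho_d)\otimes\ell\wedge e',
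\]
with $e'=\rho_2\wedge\dots\wedge\rho_d$. We have $\langle\ell_w'\wedge\gamma_J,\ell\wedge e'\rangle=-\langle\gamma_J,e'\rangle$. So the third term is the sum over $\ell$ of \eqref{eq:gammadeg}, applied to the cycle $Z\cdot X_\ell$. This is the degree of $\sum_J[\gamma_J]$ on $Z$.
\end{proof}

\subsection{Degrees on horizontal test cycles}

\begin{proposition}\label{prop:horizontal}
The degree of $\widehat\phi_L$ on a $d$-dimensional horizontal test cycle is the Fourier expansion of a smooth modular form of weight $1+\frac n2$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:fullpullback} it suffices to prove the corresponding statement for the lattice $L'$ that defines the test cycle. For this proof only we therefore take $L=H\oplus H\oplus N_J$ with $N_J$ of rank $d-1$, so that $n=d+1$. The test cycle is $\overline K_J$ itself. Choose $\ell'\in N$.

Near its degenerate fiber, $\overline K_J$ is the quotient of an open set in $X_\ell$ by $\{\pm1\}\ltimes N_J$, where $N_J$ acts by translation on $w$. Let $\deg$ denote twice the degree on the stack $\overline K_J$. It counts points of $X_\ell/N_J$ with weight one, and for it $\omega$ is numerically $\frac1{12}$ of a smooth fiber. Put
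\[
\mathfrak c=\sum\Delta(\ell,\rho_1,\dots,\rho_d)\otimes e,\qquad e=\rho_1\wedge\dots\wedge\rho_d .
\]
The sum runs over the maximal cones containing $\ell$, modulo $N_J$. The simplices $\Delta_D(\rho_1,\dots,\rho_d)$ tile $D_\R/N_J$. We show that $F_{\mathfrak c}=\deg\widehat\phi_L$, again using \eqref{eq:stokes}.

\emph{The second term.} We claim that $\partial\mathfrak c=\sum(X_\ell\cdot X_\sigma)\,\Delta_\sigma\otimes\rho_\sigma$ modulo $N_J$. For a face opposite to $\ell$, both coefficients are $1$. A face $\sigma$ with generators $\ell,\rho_2,\dots,\rho_d$ lies in two maximal cones, with further generators $\rho_1$ and $\rho_1'$. For this face the claim is the toric relation
\[
\rho_1+\rho_1'+(X_\ell\cdot X_\sigma)\,\ell\in\Z\rho_2+\dots+\Z\rho_d .
\]
So the second term is the degree of the toric part of $\mathcal R$.

\emph{The third term.} We compute the degree of the normal bundle of $B_J$ on the closure of $\ker(m\eta)$, where $\eta$ has length $d-1$. This curve is a union of torsion multisections. Each is the boundary curve $\tau_2=i\infty$ of a Shimura surface uniformized by two half-planes, with coordinates $\tau_1$ and $\tau_2$. The function $e^{2\pi i\tau_2}$ trivializes the conormal bundle along it, up to roots of unity.

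The branches of the curve at the degenerate fiber are the loci $\chi^{m\eta_{i,w}}=1$, indexed by the $w\in D/N_J$ with $m[\eta_i,w]\in\Z$ for all $i$. On the branch of $w$, the trivialization is a constant times $\chi^{-\ell_w'}$. This is clear for the zero section, and follows in general by applying a rational unipotent transformation.

Suppose $w$ is interior to $\Delta_D(\rho_1,\dots,\rho_d)$. The other $w$ are negligible as $m\to\infty$. A local equation of $X_\ell$ is $\chi^{\ell^*}$, where $[\ell^*,\ell]=1$ and $[\ell^*,\rho_i]=0$. The branch contributes the order of $\chi^{\ell_w'+\ell^*}$ along it. This order is
\[
\pm\, m^{d-1}\langle\ell_w'\wedge\eta_{1,w}\wedge\dots\wedge\eta_{d-1,w},e\rangle .
\]
The sign is fixed by the requirement that $\chi^{-\ell}=e^{2\pi i\tau_1}$ have positive order. It is thus the orientation of the coordinates $[\eta_i,w]$ on $\Delta_D(\rho_1,\dots,\rho_d)$. After dividing by $m^{2d-2}$ we have a Riemann sum for the integral of $\langle\ell_w'\wedge(\xi\otimes\xi),e\rangle$. So the third term is $\deg[\gamma_J]$. The other one-dimensional cusps do not meet $B_J$.

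\emph{The first term, outside the cuspidal part.} As before, only $T>0$ contributes. Then $x^\perp$ is a point of $\HH$. If it lies in $\Delta(\ell,\rho_1,\dots,\rho_d)$, the curve $\chi^{x_1}=\dots=\chi^{x_d}=1$ meets $X_\ell$ with multiplicity $|\langle x_1\wedge\dots\wedge x_d,e\rangle|$. This number is the same for all such simplices containing the point, and it is zero on the faces opposite to $\ell$. After unfolding by $N_J$, it is therefore the limit of the integral of \eqref{eq:thom}. No tuple with $T>0$ is orthogonal to $J$, so there is no cuspidal part, and there are no other intersection points. The first term thus equals $\deg\Cb(T,\mu)$ when $T>0$.

\emph{The cuspidal part.} This occurs only when $T\ge0$ is singular. Let $\delta$ be the generator of $\bigwedge^{d-1}N_J$ that orients $\Delta_D(\rho_1,\dots,\rho_d)$. Then $e\equiv\ell'_w\wedge\delta_w$ modulo $\ell$. By Lemma \ref{lem:estimate}(3) we may replace $e$ by $\ell'_w\wedge\delta_w$.

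The only vector of the frame in \eqref{eq:Xi} that pairs nontrivially with $\ell'_w$ is $\nu'$, and $[\nu',\ell_w']=-h/2$. By \eqref{eq:Xibound} the terms with $j\ge1$ tend to zero. The limit is the integral of $\Xi_0$ over $0<h<\infty$. If $\rank(T)<d-1$ then $\Xi_0=0$. In that case $\deg\Cb(T,\mu)=0$ as well, since $\omega^2$ vanishes on $\overline K_J$.

If $\rank(T)=d-1$ we may assume $T=\mathrm{diag}(T_0,0)$. Then $\bar x_d=0$, and both sides vanish unless $\mu_d=0$. Using \eqref{eq:cov}, diagonalize $v$ by a unipotent matrix that leaves $x_d=a\ell$ unchanged, and let $v'$ be the last diagonal entry. The last factor of $\Xi_0$ is
\[
h^{-1}\,G(a/h)\,dh\otimes\nu',\qquad G(s)=\sqrt{2v'}\,e^{-2\pi v's^2}\Big(s^2-\frac1{4\pi v'}\Big).
\]
Only the terms $[\bar x_i,dw]\otimes\bar x_{i,w}$ survive in the other factors. Their Gaussians, summed over $a_1,\dots,a_{d-1}$, have mean $1$ on $D_\R/N_J$.

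Put $\xi=\bar x_1\wedge\dots\wedge\bar x_{d-1}$. The simplices are oriented by $-dh$ followed by $\delta$, so $\bar x$ contributes
\begin{align*}
\frac{\langle\xi,\delta\rangle^2}2\int_0^\infty\sum_{a\in\Z}G(a/h)\,dh
&=-\frac{\langle\xi,\delta\rangle^2}2\sum_{k\ne0}\int_0^\infty\frac{k^2h^3}{4v'^2}\,e^{-\pi k^2h^2/2v'}\,dh\\
&=-\frac{\langle\xi,\delta\rangle^2}{12}.
\end{align*}
The first equality is Poisson summation. Now $\langle\xi,\delta\rangle^2$ is the degree of the isogeny $(\bar x_1,\dots,\bar x_{d-1}):E\otimes N_J\to E^{d-1}$. The sum over $\bar x$ is therefore $-\frac1{12}$ times the degree of the closure of $Z(T,\mu)$ on a fiber. By Proposition \ref{prop:naive} this is $\deg\Cb(T,\mu)$.
\end{proof}

\begin{proposition}\label{prop:low}
Theorem \ref{thm:main} holds when $L$ is self-dual and $n\ge3d+4$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:numerical}, every linear functional on $\CH^d(\Mb)$ is the sum of one that kills $\mathrm{Taut}^d$ and a combination of degrees on test cycles. Apply Propositions \ref{prop:modtaut}, \ref{prop:toric} and \ref{prop:horizontal}. The coefficients span a finite-dimensional space because $\mathrm{Taut}^d$ and the space of holomorphic forms of weight $1+\frac n2$ are both finite-dimensional.
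\end{proof}

\section{Modularity for all lattices and all codimensions}\label{s:all}

From now on $L$ and $d$ are arbitrary. An element of $S_{L,d}$ or $S_{L,d}^*$ is \emph{even} if it is invariant under $\mu\mapsto-\mu$.

\subsection{Siegel theta series}

The weights of the series $\vartheta_\Lambda$ are congruent to $1-\frac n2$ modulo $4$. Fix one of these weights $k_0>2d+1$. Write $|_k$ for the slash action of weight $k$ and representation $\omega_{L,d}$.

Fix $\tau_0\in\mathcal H_d$, and let $\mathcal O$ be the ring of germs of holomorphic functions at $\tau_0$. Let $\mathcal T\subset\mathcal O\otimes S_{L,d}$ be the submodule generated by the $\vartheta_\Lambda$ of weight at least $k_0$. Let $G_0$ be the finite group of $g\in\Sp_{2d}(\Z)$ that fix $\tau_0$ and satisfy $\det(C_g\tau_0+D_g)^4=1$, where $(C_g\ D_g)$ is the bottom row of $g$.

The following lemma rests on the doubling method, which B\"ocherer \cite{Boc} used to solve the basis problem for scalar forms.

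\begin{lemma}\label{lem:span}
Let $\tau'\in\mathcal H_d$ be very general. For all $s\in S_{L,d}$ and all $k=k_0+4i$ with $i\ge0$,
\[
\sum_{g\in G_0}\big(\det(\tau+\tau')^{-k}s\big)\big|_kg\ \in\ \mathcal T .
\]
In particular, if the stabilizer of $\tau_0$ is $\{\pm1\}$, then $\mathcal T$ consists of all even germs.
\end{lemma}

\begin{proof}
Consider the Siegel Eisenstein series $E_k=\sum_\gamma\phi_0|_k\gamma$ of genus $2d$, with values in $S_{L,d}\otimes S_{L,d}$. By the Siegel--Weil formula \cite{Weil} it is an average of the genus $2d$ theta series of complements of rank $2k$. At $Z=\mathrm{diag}(\tau,\tau')$ such a series equals $\vartheta_\Lambda(\tau)\otimes\vartheta_\Lambda(\tau')$. Apply any linear functional to the second factor. We find that
\[
\sum_\gamma a_\gamma(\tau)\,b_\gamma(\tau)^i\in\mathcal T\qquad\text{for all }i\ge0,
\]
where $a_\gamma$ is the term of $\gamma$ in weight $k_0$, and $b_\gamma=\det(C_\gamma Z+D_\gamma)^{-4}$. Near $\tau_0$ the sum $\sum|a_\gamma|$ converges uniformly, and $b_\gamma$ tends uniformly to $0$.

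Let $\gamma_0$ act by $Z\mapsto AZ\,{}^tA$, with $A=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ in blocks of size $d$, followed by inversion in the first $d$ variables. The formulas for the Weil representation show that its term in $E_k$ is a nonzero multiple of
\[
\det(\tau+\tau')^{-k}\sum_\mu\phi_\mu\otimes\phi_\mu .
\]
By Runge's theorem there are polynomials $P_j$ that converge uniformly to $1$ near $b_{\gamma_0}(\tau_0)$, and to $0$ near the origin and near all other values $b_\gamma(\tau_0)$. The sums $\sum a_\gamma b_\gamma^iP_j(b_\gamma)$ lie in $\mathcal T$. By Krull's intersection theorem, $\mathcal T$ is closed under uniform limits on a neighborhood of $\tau_0$. So $\mathcal T$ contains the sum of $a_\gamma b_\gamma^i$ over the $\gamma$ with $b_\gamma(\tau_0)=b_{\gamma_0}(\tau_0)$. It remains to show that these are exactly the cosets of $\gamma_0\cdot(g,1)$ with $g\in G_0$.

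Since $\tau'$ is very general, the equality $b_\gamma(\tau_0)=b_{\gamma_0}(\tau_0)$ holds identically in $\tau'$. The coset of $\gamma$ is determined by the rational Lagrangian $X_\gamma\subset\C^{2d}\oplus\C^{2d}$ killed by its bottom row. For $\gamma_0$ this is the graph of an integral anti-symplectic involution $\epsilon$. Let $F_\tau\subset\C^{2d}$ be the Lagrangian attached to $\tau$.

At $\tau=\tau_0$, the polynomial $\det(C_\gamma Z+D_\gamma)$ in $\tau'\in\Sym_d(\C)$ vanishes exactly when $F_{\tau'}$ meets the Lagrangian
\[
\{x':(x,x')\in X_\gamma\text{ for some }x\in F_{\tau_0}\}.
\]
The zero set determines this Lagrangian, which must therefore be $\epsilon F_{\tau_0}$. As the latter contains no nonzero real vector, $X_\gamma$ meets the second summand trivially. Hence $X_\gamma$ is the graph of $\epsilon g$ for some $g\in\Sp_{2d}(\Q)$ fixing $\tau_0$. Then
\[
\det(C_\gamma Z+D_\gamma)=\pm\, m\,\det(C_g\tau+D_g)\det(g\tau+\tau'),
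\]
where $m$ is a positive integer that equals $1$ exactly when $g$ is integral. Since $|\det(C_g\tau_0+D_g)|=1$, our equality holds if and only if $g\in G_0$.

For the last claim, note that $-1$ acts by $\phi_\mu\mapsto\phi_{-\mu}$.
\end{proof}

\begin{proposition}\label{prop:separate}
Let $\phi=\sum_{T\ge0}c(T)q^T$ be a formal series with even coefficients in $S_{L,d}^*$, in which the $T$ have bounded denominators. Let $R$ be a smooth function on $\mathcal H_d$ with even values in $S^*_{L,d}$. Suppose that, for every complement of rank at least $2k_0$, the series $\phi\cdot\vartheta_\Lambda$ converges absolutely on $\mathcal H_d$, and that $\phi\cdot\vartheta_\Lambda+R\cdot\vartheta_\Lambda$ is modular of weight $1+\frac{n^\sharp}2$. Then $\phi$ converges absolutely, and $\phi+R$ is modular of weight $1+\frac n2$ and representation $\omega_{L,d}^*$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:span} there are complements whose theta series form a basis of the even part of $S_{L,d}$ at some point. Let $\delta\ne0$ be their determinant. By Cramer's rule the formal product $\delta\phi$ converges to a holomorphic function $p$.

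The meromorphic function $h=p/\delta$ satisfies $h\cdot\vartheta_\Lambda=\phi\cdot\vartheta_\Lambda$ for all our $\Lambda$. Hence $h+R$ satisfies the transformation law on a dense open set. Since $R$ is continuous, the polar divisor of $h$ is invariant under $\Sp_{2d}(\Z)$. We show that it is empty.

By Lemma \ref{lem:span}, $h$ is holomorphic wherever the stabilizer is $\{\pm1\}$. So each polar component is fixed pointwise by some $g\ne\pm1$. The eigenvalues of $g$ on the tangent space are the products $\lambda_i\lambda_j$ with $1\le i\le j\le d$, for certain roots of unity $\lambda_i$. Exactly one of these products differs from $1$. This forces $d=1$, or $d=2$ and $\{\lambda_1,\lambda_2\}=\{1,-1\}$.

Suppose $d=2$. Then $g$ is an involution whose eigenspaces are symplectic planes, so it preserves a rational Lagrangian. After conjugating we may assume that it lies in the Siegel parabolic. Its fixed divisor is then stable under translation by real multiples of a positive definite integral matrix $S$.

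Grade all $q$-series by $\mathrm{Tr}(TS)$. The graded pieces of $\phi$ are finite sums. The graded pieces of $\delta$ are its Fourier coefficients along these translations, so they vanish on the divisor to at least the same order as $\delta$. The same is then true of the graded pieces of $p=\delta\phi$, and hence of $p$. So $h$ has no pole there.

Suppose $d=1$, and let $\tau_0$ be any point. The germ $(\tau-\bar\tau_0)^{-4}$ is a unit that is $G_0$-invariant in weight $4$. The function $\big((\tau-\bar\tau_0)/(\tau+\tau')\big)^4$ is a local coordinate. Dividing the germs of Lemma \ref{lem:span} by powers of the unit, we see that $\mathcal T$ contains the $G_0$-average, in weight $1-\frac n2$, of every germ $F$.

The polar part of $h$ is $G_0$-invariant in weight $1+\frac n2$. So the residue of $(h\cdot F)\,d\tau$ at $\tau_0$ is unchanged when $F$ is replaced by its average, and it is then zero. As $F$ is arbitrary, $h$ has no pole at $\tau_0$.

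Thus $h$ is holomorphic and periodic. Restrict it to a line $\tau+z\cdot1_d$ on which $\delta$ is not identically zero. There it is a quotient of two power series in a root of $e^{2\pi iz}$, so its expansion is their formal quotient. That quotient is $\phi$, graded by $\mathrm{Tr}(T)$. Hence $\phi$ is the Fourier expansion of $h$, and converges absolutely.
\end{proof}

\subsection{The main result}\label{ss:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $\widehat\phi_L=\phi+R$, where $\phi$ is the formal series of the classes $\Cb(T,\mu)$, and $R$ is the convergent series of the classes $\mathcal R(T,\mu,v)$. Both are even. Choose $k_0$ so large that $n+2k_0\ge3d+4$.

Let $\Lambda$ be any complement of rank at least $2k_0$. Choose a fan of $L^\sharp$ that is compatible with $L$, and that induces a refinement of the given fan fine enough for Proposition \ref{prop:independence}. Let $\pi$ be the map from the refined compactification to $\Mb$. By Propositions \ref{prop:independence} and \ref{prop:fullpullback},
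\[
\widehat\phi_L\cdot\vartheta_\Lambda=\pi_*f^*\widehat\phi_{L^\sharp}.
\]
By Proposition \ref{prop:low} the right side converges, is modular of weight $1+\frac{n^\sharp}2$, and has coefficients in a finite-dimensional space. After applying any linear functional on $\CH^d(\Mb)$, the hypotheses of Proposition \ref{prop:separate} are therefore satisfied. This proves convergence and modularity.

Finally, consider the finitely many complements used to form $\delta$ in the proof of that proposition. The coefficients of their contractions $\phi\cdot\vartheta_\Lambda$ span a finite-dimensional subspace of $\CH^d(\Mb)$. A functional that kills this subspace gives $h=0$, so it kills every $\Cb(T,\mu)$. Hence all the classes $\Cb(T,\mu)$ lie in that subspace.
\end{proof}

\end{document}
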